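\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathscr F}
\newcommand{\E}{\mathscr E}
\newcommand{\G}{\mathscr G}
\newcommand{\Hn}{\mathcal H^{n-1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathbf m}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\fh}{f_{\rm hom}}
\newcommand{\gh}{g^\ell_{\rm hom}}
\newcommand{\step}[2]{\medskip\noindent\textit{Step #1: #2.}}
\DeclareMathOperator{\dist}{dist}

\title[Meyers estimates for fracture and damage]{Meyers estimates and convergence
rates for fracture and damage in heterogeneous materials}
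\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the gradient of a minimiser of a brittle fracture energy is integrable
above the natural exponent when the bulk and surface coefficients are merely
measurable. The result holds in every dimension, for vector-valued maps, and for every
growth exponent $p>1$. It extends De Giorgi's higher-integrability conjecture, known for
the Mumford-Shah functional, to arbitrary heterogeneous materials, and its proof uses no
regularity of the crack. We establish a counterpart for gradient damage models. As a
consequence, for periodic materials in antiplane shear, the minimal damage energy
converges to the homogenised fracture energy at an algebraic rate, uniformly in the ratio
between the damage length and the period.
\end{abstract}

\maketitle

{\small
\noindent\textbf{Keywords:} free-discontinuity problems, higher integrability, gradient
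damage models, quantitative homogenisation.

\noindent\textbf{MSC 2020:} 49J45, 49N60, 49Q20, 74Q05, 74R10.}

\section{Introduction}

A gradient damage model describes a brittle body $A\subset\R^n$ through a displacement
$u$ and a phase field $v\in[0,1]$, which is small where the material is broken. If the
material properties vary on a scale $\delta$, the energy reads
\begin{equation}\label{i:AT}
\int_A(v^2+\eta)f\Big(\frac x\delta,\nabla u\Big)\dd x
+\int_A\Big(\frac{(1-v)^2}{\e}+\e\,h\Big(\frac x\delta,\nabla v\Big)\Big)\dd x ,
\end{equation}
where $\e$ is the damage length and $\eta\ll\e$ is a residual stiffness. Since the work of
Ambrosio and Tortorelli \cite{AT}, such functionals are regarded as regularisations of
brittle fracture energies
\begin{equation}\label{i:MS}
\int_Af(x,\nabla u)\dd x+\int_{S_u}g(x,\nu_u)\dd\Hn .
\end{equation}

The homogenisation of both models is governed by a decoupling principle: the effective
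stiffness is determined by the bulk term alone, and the effective toughness by the surface
term alone. This was proved in \cite{BDV,GP,CDMSZ} for \eqref{i:MS} and in \cite{BMZ} for
phase-field energies. Bach, Esposito, Marziani, and Zeppieri \cite{BEMZ} then determined
the effective toughness $\gh$ of \eqref{i:AT} as a function of $\ell=\lim\e/\delta$, and
deduced the convergence of minimum values.

These results are qualitative. Error estimates are available for bulk energies (see, e.g.,
\cite{AS}) and, to a lesser extent, for surface energies \cite{CL,BR}. We know of none for
the homogenisation of the coupled problem. The obstruction is that elastic energy might
concentrate in a thin layer around the crack, where it would act as an additional
toughness. In elliptic homogenisation, boundary layers are controlled by Meyers' estimate
$\nabla u\in L^{2+\gamma}$ \cite{Me,GG}, which requires no regularity of the coefficients.

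For free-discontinuity problems, higher integrability was conjectured by De Giorgi
\cite{DG}, and it was related to the size of the singular set in \cite{AFH}. For the
Mumford-Shah functional, integrability with some exponent larger than $2$ was proved by
De Lellis and Focardi \cite{DLF} in the plane and by De Philippis and Figalli \cite{DPF} in
every dimension; see \cite{LM,LL} for related energies. These proofs rely on density lower
bounds \cite{DCL} and on an $\e$-regularity theorem for the crack \cite{AFP,Da}. This
theory is not available for composites with measurable coefficients. Nor does
$\e$-regularity apply to their homogenised limits, whose surface density is only known to be
a norm.

In this paper we prove Meyers' estimate for \eqref{i:MS} under growth conditions alone
(Theorem~\ref{t:meyers}). We also prove a large-scale version for \eqref{i:AT}
(Theorem~\ref{t:diffuse}). With these two results we make the decoupling principle
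quantitative. For periodic materials and scalar displacements, the minimum values studied
in \cite{BEMZ} differ from the homogenised ones by at most
\[
C\,(\e+\delta+\eta/\e)^\alpha ,
\]
where $C$ and $\alpha>0$ do not depend on $\e/\delta$ (Theorem~\ref{t:rate}).

We now describe the two ideas behind the higher integrability. The first is a decay
estimate in balls where $u$ is close to two constants. There the region in which $u$ takes
other values can be merged with one of the two main phases, which removes a definite
portion of its boundary from the crack. This comparison is borrowed from the elimination
lemmas for minimal partitions \cite{TC,Le}. It provides an isoperimetric inequality for the
level sets of $u$, and hence a De Giorgi iteration in a cracked domain about which nothing
else is known. It follows that, in a blow-up, elastic energy can concentrate only on an
$\Hn$-negligible set.

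Concentration on such a set is not excluded, so we do not obtain a reverse H\"older
inequality and Gehring's lemma does not apply. The second idea is to compare the elastic
energy $\mu$ with the total energy $\sigma\ge\mu$. The latter satisfies
$\sigma(B_r)\le Cr^{n-1}$, so it cannot follow $\mu$ onto a negligible set. Therefore, each
time the density of $\mu$ increases by a large factor, the sum
$\sum_Q\sqrt{\mu(Q)\sigma(Q)}$ over the corresponding stopping cubes decreases by a fixed
factor. This sum is the Hellinger affinity familiar from Kakutani's theorem \cite{Ka}. It
dominates $\sum_Q\mu(Q)$, which therefore decays like a power of the density.

The exponents $\gamma$ and $\alpha$ come from compactness arguments and are not explicit.
Energies depending only on the symmetrised gradient are not covered.

\subsection{Outline of the paper}
Section~\ref{s:setting} contains the setting and some preliminaries, and
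Section~\ref{s:main} the main statements. In Section~\ref{s:abstract} we deduce
non-concentration from three abstract properties, which we verify for both models in
Section~\ref{s:cacc}. Section~\ref{s:cell} is devoted to the periodic surface term and
Section~\ref{s:rate} to the rate of convergence. A covering lemma is proved in the appendix.

\section{Setting of the problem and preliminary results}\label{s:setting}

\subsection{Notation}
\begin{enumerate}[label=(\alph*)]
\item $n\ge2$ and $m\ge1$ are integers. For $E\subset\R^n$, $|E|$ is the Lebesgue measure,
$\one_E$ the characteristic function, and $\partial^*E$ the reduced boundary.
\item $N_r(E):=\{\dist(\cdot,E)<r\}$ and $N_0(E):=E$. For $\Omega$ open,
$\Omega_r:=\{\dist(\cdot,\R^n\setminus\Omega)>r\}$.
\item $sQ$ is the concentric dilation of a cube or ball $Q$, and $Q^\nu_R$ is a cube of
side $R$, centred at $0$, with two faces normal to $\nu$.
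\item $\langle s\rangle:=\max\{-1,\min\{s,1\}\}$ for $s\in\R$.
\item $\Sigma\subset\R^m$ is \emph{$t$-separated} if it consists of one point, or of two
points at distance at least $10t$.
\item $GSBV^p$, the discontinuity set $S_u$, and its normal $\nu_u$ are as in
\cite{AFP,BEMZ}.
\end{enumerate}
The constants $C,c>0$ may change at each occurrence. They never depend on $\e$, $\delta$,
or $\eta$.

\subsection{Setting of the problem}
Let $f,h:\R^n\times\R^n\to[0,+\infty)$ be Borel functions and let $0<c_1\le c_2$. We
consider the following hypotheses:
\begin{itemize}
\item[$(f1)$] (growth) $c_1|\xi|^2\le f(x,\xi)\le c_2|\xi|^2$;
\item[$(f2)$] (convexity) $f(x,\cdot)$ is convex;
\item[$(h1)$] (growth) $c_1|\xi|^2\le h(x,\xi)\le c_2|\xi|^2$;
\item[$(h2)$] (homogeneity and continuity) $h(x,s\xi)=s^2h(x,\xi)$ for $s\in\R$, and
$h(x,\cdot)$ is Lipschitz on the unit ball, uniformly in $x$;
\item[$(per)$] (periodicity) $f(\cdot,\xi)$ and $h(\cdot,\xi)$ are $\Z^n$-periodic.
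\end{itemize}
Let $A$ be a bounded open set with Lipschitz boundary, $q\ge1$, and
$u_0\in L^\infty(\R^n)$ with $|u_0|\le1$. For $\e,\delta>0$ and $\eta\ge0$ set
\begin{gather*}
\F^s(v,U):=\int_U\Big(\frac{(1-v)^2}\e+\e h\Big(\frac x\delta,\nabla v\Big)\Big)\dd x,\\
\E_\eta(u,v,A):=\int_A\Big((v^2+\eta)f\Big(\frac x\delta,\nabla u\Big)+|u-u_0|^q\Big)\dd x
+\F^s(v,A).
\end{gather*}
Let $M_{\e,\delta,\eta}$ be the infimum of $\E_\eta(\cdot,\cdot,A)$ on
$W^{1,2}(A)\times W^{1,2}(A;[0,1])$.

Under all five hypotheses we set $\ell:=\e/\delta$. We let $\fh$ and $\gh$ be the effective
densities of \cite[Theorem 3.1]{BEMZ}, which are recalled in \eqref{e:fhom} and
\eqref{e:ghom} below. The function $\fh$ is convex and satisfies $(f1)$. The
one-homogeneous extension of $\gh$ is a norm \cite[Remark 4.3 and Proposition 6.1]{BEMZ},
with values in $[2\sqrt{c_1},2\sqrt{c_2}]$ on the unit sphere. For $\Omega$ bounded and
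open, $M^\ell(\Omega)$ is the minimum over $GSBV^2(\Omega)$ of
\[
\E^\ell(u,\Omega):=\int_\Omega\big(\fh(\nabla u)+|u-u_0|^q\big)\dd x
+\int_{S_u\cap\Omega}\gh(\nu_u)\dd\Hn .
\]
Replacing $u$ by $\langle u\rangle$ does not increase any of these energies, and we tacitly
do so for all competitors.

\subsection{Preliminary remarks on $GSBV$ functions}
Let $B$ be a ball or a cube, and let $u\in GSBV^p(B;\R^m)$. For $t>0$ set
$\Theta(t):=\Hn(S_u)+t^{-1}\int_B|\nabla u|\dd x$. We use the following facts.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} There is a Caccioppoli partition of $B$, with total perimeter at most
$C\Theta(t)$, on each piece of which $u$ is within $t$ of a constant.
\item\label{P2} There is $z\in\R^m$ such that $|\{|u-z|>t\}|\le C\Theta(t)^{n/(n-1)}$ for
all $t>0$.
\item\label{P3} Caccioppoli partitions of $B$ with equibounded perimeter, ordered by volume,
subconverge in measure to a Caccioppoli partition. For any Caccioppoli partition,
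$\Hn$-a.e.\ point is \emph{regular}: either one piece has density $1$ there, or two pieces
have density $1/2$ \cite[Theorems 4.17 and 4.19]{AFP}.
\item\label{P4} If $m=1$ and $p=2$, there is $W\in W^{1,2}(B)$ with
$\|\nabla W\|_{L^2}\le C\|\nabla u\|_{L^2}$ and $|\{W\neq u\}|\le C\Hn(S_u)^{n/(n-1)}$.
\end{enumerate}
The first two follow by applying the coarea formula to each component, together with the
relative isoperimetric inequality for \ref{P2}. Property \ref{P4} is proved in \cite{CCS}
for vector fields, with symmetrised gradients in place of gradients. To obtain our version,
apply that result to $ue_1$ and use Korn's inequality. The skew-symmetric part is controlled
as soon as the two fields agree on half of $B$; otherwise $W=0$ will do.

\subsection{Preliminary remarks on the phase-field functional}

\begin{remark}[The residual stiffness]\label{r:eta}
We extend $\E_0(\cdot,\cdot,\Omega)$ to the pairs with $v\in W^{1,2}(\Omega;[0,1])$,
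$|u|\le1$, and $vu\in W^{1,2}(\Omega)$, by setting $v\nabla u:=\nabla(vu)-u\nabla v$. Thus
$u$ may jump where $v$ vanishes. Let $M_0(\Omega)$ be the infimum over this class. Then
\begin{equation}\label{e:eta}
M_0(A)\le M_{\e,\delta,\eta}\le M_0(A)+C\lambda^{1/3}
\qquad\text{whenever }\e+\eta/\e\le\lambda\le1/8 .
\end{equation}
Indeed, let $\zeta:=\lambda^{1/3}$ and replace $(u,v)$ by
$\big(\langle(2v/\zeta-1)_+\rangle u,\,(v-\zeta)_+/(1-\zeta)\big)$. For pairs of bounded
energy, the surface term increases by at most $C\zeta$ and the lower-order term by at most
$C|\{v<\zeta\}|\le C\e$. The term containing $\eta$ is at most $C\eta/(\e\zeta^2)$.
\end{remark}

\begin{remark}[The signed phase field]\label{r:signed}
For $w\in W^{1,2}_{\rm loc}$ with $|w|\le1$ set $\G(w,U):=\F^s(|w|,U)$. If
$\{w>0\}\subset E\subset\{w\ge0\}$, Young's inequality gives
\begin{equation}\label{e:MM}
\int_U\Big(|\nabla\langle2w\rangle|+\frac1\e\big|\langle2w\rangle+1-2\one_E\big|\Big)\dd x
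\le C\,\G(w,U).
\end{equation}
Hence, for every ball or cube $B$ of diameter $r\ge\e$ and every $|y|<r$,
\begin{equation}\label{e:poin}
\begin{gathered}
\min\{|B\cap E|,|B\setminus E|\}\le Cr\,\G(w,B),\\
\|\one_E(\cdot+y)-\one_E\|_{L^1(U)}\le Cr\,\G(w,N_r(U)).
\end{gathered}
\end{equation}
For a half-space $H=\{x\cdot\nu>s\}$, with $|\nu|=1$, let
$w_H:=\langle(x\cdot\nu-s)/\e\rangle$. In the periodic case, for every $s$,
\begin{equation}\label{e:ghom}
\gh(\nu)=\lim_{R\to\infty}R^{1-n}\inf\{\G(w,Q_R^\nu): w=w_H\text{ outside }Q^\nu_R\}.
\end{equation}
To see this, recall that after rescaling the formula in \cite{BEMZ} minimises
$\F^s(v,Q^\nu_R)$ over pairs with $v\nabla u=0$ and one-dimensional boundary values. Such a
pair gives $w=v(2\one_{\{u>1/2\}}-1)\in W^{1,2}$, as one checks by smoothing the step
function. Conversely, $w$ gives the pair $u=(1+\langle w/\zeta\rangle)/2$,
$v=(|w|-\zeta)_+/(1-\zeta)$, whose energy is at most $(1-\zeta)^{-2}\G(w,Q^\nu_R)$, for any
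$\zeta\in(0,1)$. Finally, one-dimensional boundary values can be exchanged at a cost
$O(R^{n-2})$, by enlarging the cube by a bounded amount and letting the phase field vanish
near the junction.
\end{remark}

\section{Statement of the main results}\label{s:main}

Let $\Omega\subset\R^n$ be open, $p>1$, and $\Lambda\ge1$. We call
$u\in GSBV^p(\Omega;\R^m)$ a \emph{$\Lambda$-quasiminimiser} if
\begin{equation}\label{e:qm}
\int_B|\nabla u|^p\dd x+\Hn(S_u\setminus S_w)\le
\Lambda\Big(\int_B(1+|\nabla w|^p)\dd x+\Hn(S_w\setminus S_u)\Big)
\end{equation}
for every ball $B\subset\subset\Omega$ and every $w\in GSBV^p(\Omega;\R^m)$ equal to $u$
outside $B$. This class contains all local minimisers of
\[
\int_\Omega F(x,u,\nabla u)\dd x+\int_{S_u}g(x,\nu_u)\dd\Hn
\]
whenever $F$ and $g$ are Borel, $c_1|\xi|^p-c_2\le F(x,z,\xi)\le c_2(1+|\xi|^p)$, and
$c_1\le g(x,\nu)=g(x,-\nu)\le c_2$.

\begin{theorem}[Higher integrability]\label{t:meyers}
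There are $\gamma,C>0$, depending only on $n,m,p,\Lambda$, such that every
$\Lambda$-quasiminimiser satisfies
\[
\int_{B_R}|\nabla u|^{p(1+\gamma)}\dd x\le CR^{\,n-1-\gamma}
\qquad\text{whenever }B_{4R}\subset\Omega\text{ and }R\le1 .
\]
\end{theorem}

\begin{theorem}[Non-concentration for damage models]\label{t:diffuse}
Assume $(f1)$, $(h1)$, and $(h2)$. There are $\gamma,C>0$, depending only on
$n,c_1,c_2,q,A$, with the following property. Let $\e+\eta/\e\le\lambda\le1$ and
$\vt:=\lambda^{1/(32n)}$. If $|u|\le1$ and
$\E_\eta(u,v,A)\le M_{\e,\delta,\eta}+\lambda$, then
\[
\int_Zv^2|\nabla u|^2\dd x\le CR^{n-1}\Big(\frac{|N_\vt(Z)|}{R^n}\Big)^\gamma
\]
whenever $B_{4R}\subset A$, $\vt\le R\le1$, and $Z\subset B_R$ is a Borel set.
\end{theorem}

\begin{theorem}[Rate of convergence]\label{t:rate}
Assume $(f1)$, $(f2)$, $(h1)$, $(h2)$, and $(per)$. There are $\alpha,C>0$, depending only
on $n,c_1,c_2,q,A$, such that for all $\e,\delta>0$ and $\eta\ge0$
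\[
\big|M_{\e,\delta,\eta}-M^{\e/\delta}(A)\big|\le C\Big(\e+\delta+\frac\eta\e\Big)^\alpha .
\]
\end{theorem}

\begin{remark}
No relation between $\e$ and $\delta$ is assumed in Theorem~\ref{t:rate}. Replacing $\gh$ by
another norm $g$ with the same bounds changes $M^\ell(A)$ by at most
$C\max_{|\nu|=1}|\gh(\nu)-g(\nu)|$. Hence the three regimes of \cite{BEMZ} enter the error
only through the dependence of the surface cell formula on $\ell$.
\end{remark}

\section{An abstract non-concentration result}\label{s:abstract}

Let $u:\Omega\to\R^m$ be measurable. Let $\mu\le\sigma$ be Radon measures on $\Omega$, where
$\mu$ is absolutely continuous with density $\mu'\ge1$. Given $\Sigma\subset\R^m$ and
concentric balls $B_\rho$, set $G:=\dist(u,\Sigma)$ and
\[
V(t,\rho):=|\{G>t\}\cap B_\rho|,\qquad X(t,\rho):=\int_{B_\rho}\min\{G,t\}^p\dd x .
\]
For $\rho'=\rho+\Delta$ we also set
\[
\mathcal R:=\mu(B_{\rho'}\setminus B_\rho)+\frac{X(t,\rho')}{\Delta^p}
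+\frac{V(t,\rho')}{\Delta}
+\frac{\mu(B_{\rho'})^{\frac1p}V(t,\rho')^{1-\frac1p}}{t}+|B_{\rho'}| .
\]
Let $\vt\in[0,1)$. We say that $(u,\mu,\sigma)$ is \emph{$(\Lambda,\vt)$-admissible} if the
following properties hold for balls and cubes compactly contained in $\Omega$, of diameter at
most $4$.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $\sigma(B_r)\le\Lambda r^{n-1}$ for $r\ge\vt^4$.
\item\label{A2} On every ball or cube $B$ of diameter at least $\vt^4$ there is
$\tilde u\in GSBV^p(B;\R^m)$ with $|\{\tilde u\ne u\}|\le\vt|B|$,
$|\nabla\tilde u|^p\le\Lambda\mu'$, and $\Hn(S_{\tilde u})\le\Lambda\sigma(B)$.
\item\label{A3} If $t\ge\vt^4$, $\vt^4\le\Delta\le\rho$, and $\Sigma$ is $t$-separated, then
\[
V(2t,\rho)^{1-\frac1n}+\mu(B_\rho)\le\Lambda\mathcal R .
\]
If $\Sigma$ is a single point, then also $\sigma(B_\rho)\le\Lambda\mathcal R$.
\end{enumerate}
These properties are invariant under the rescaling which dilates space by $1/r$, divides $u$
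by $r^{1-1/p}$, and divides the measures by $r^{n-1}$. Apart from the rescaled lower bounds
on the parameters, the only changes are that $\mu'\ge r$ and that the last term of
$\mathcal R$ becomes $r|B_{\rho'}|$.

In this section $(u,\mu,\sigma)$ is $(\Lambda,\vt)$-admissible and $\vt\le\vt_0$. The
threshold $\vt_0>0$ and all other constants depend only on $n,m,p,\Lambda$.

\begin{theorem}\label{t:abstract}
There is $\gamma\in(0,1/n]$ such that, if $B_{4R}\subset\Omega$ and $\vt\le R\le1$, then
\[
\mu(Z)\le CR^{n-1}\big(|N_\vt(Z)|/R^n\big)^\gamma
\qquad\text{for every Borel set }Z\subset B_R .
\]
\end{theorem}

\subsection{Balls in which $u$ is close to two values}
In the next two lemmas $B_r\subset\subset\Omega$ and $\vt^2\le r\le1$.

\begin{lemma}\label{l:DG}
There are $\theta_0,K_0>0$ with the following property. Let $0<t_0\le t\le r^{1-1/p}$ and
let $\Sigma$ be $t$-separated. If $t_0^p\ge K_0r^{p-n}\mu(B_r)$ and
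$V(t_0,r)\le\theta_0r^n$, then
\[
V(t,r/2)\le Cr^n(t_0/t)^{p(1+\frac1n)} .
\]
\end{lemma}

\begin{proof}
Rescale to $r=1$. We may assume that $t_0$ is smaller than a constant to be fixed below,
since otherwise the conclusion is trivial. Let $\rho_0=1$ and $\rho_j\downarrow1/2$, with
$\rho_j-\rho_{j+1}=c(j+1)^{-2}$. Set
\[
t_j:=2^jt_0,\qquad V_j:=V(t_j,\rho_j),\qquad a_j:=\theta_02^{-jp(1+1/n)} .
\]
It suffices to show by induction that $V_j\le a_j$ as long as $t_j\le t$. For these indices
$2^j\le1/t_0$. Since $\mu'\ge\vt^2$ after rescaling, we have $j\le C|\log\vt|$, and the
restrictions on $t$ and $\Delta$ in \ref{A3} are met if $\vt_0$ is small.

Suppose that $V_i\le a_i$ for $i\le j$. Then
$X(t_j,\rho_j)\le Ct_0^p+\sum_{i<j}t_{i+1}^pa_i\le Ct_0^p$, and \ref{A3} gives
\[
\Big(\frac{V_{j+1}}{a_{j+1}}\Big)^{1-\frac1n}\le
C(j+1)^2a_j^{\frac1n}+CK_0^{-\frac1p}2^{-j}a_j^{\frac1n-\frac1p}
+C(j+1)^{2p}t_0^p\,a_j^{\frac1n-1}.
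\]
The first term is at most $1/3$ for all $j$ if $\theta_0$ is small. Since
$(1+\frac1n)(1-\frac pn)\le1$, the second is at most $1/3$ for all $j$ if $K_0$ is then
chosen large. The third is at most $C\theta_0^{-1}t_0^{p/n^2}(1+|\log t_0|)^{2p}$, hence at
most $1/3$ for small $t_0$.
\end{proof}

\begin{lemma}\label{l:decay}
There is $\theta_1>0$ with the following property. Let $\Sigma$ be $r^{1-1/p}$-separated and
let $|B_r|\le\theta_1\mu(B_r)$. If $V(t,r)\le\theta_1r^n$ for some $t$ with
$t^p\le\theta_1r^{p-n}\mu(B_r)$, then $\mu(B_{r/4})\le5^{-n-1}\mu(B_r)$.
\end{lemma}

\begin{proof}
Rescale to $r=1$ and set $\omega:=\mu(B_1)\le\Lambda$. Lemma~\ref{l:DG} with
$t_0^p=K_0\omega$ gives
\[
V(s,1/2)\le\min\big\{\theta_1,\,C(\omega/s^p)^{1+\frac1n}\big\}
\qquad\text{for }t\le s\le1,
\]
where the second bound is trivial for $s<t_0$. Evaluating at $s=1$, and integrating with
respect to $s^p$, we get
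$V(1,1/2)+X(1,1/2)\le C\theta_1^{1/(n+1)}\omega$.

Given $N\in\N$, there is an annulus of width $\Delta=1/(4N)$ in $B_{1/2}\setminus B_{1/4}$
of measure at most $\omega/N$. Property \ref{A3} at level $1$ then yields
$\mu(B_{1/4})\le C(N^{-1}+N^p\theta_1^c)\omega$. We choose first $N$, and then $\theta_1$
and $\vt_0$.
\end{proof}

\subsection{Loss of affinity}
For a cube $Q$ set $\mathfrak a(Q):=\sqrt{\mu(Q)\sigma(Q)}$. Let $c_0\in(0,1)$ be the
dimensional constant fixed in the proof of Theorem~\ref{t:abstract}. With $R$ as in that
theorem, we call $Q$ \emph{balanced} if it meets $B_R$, has diameter in $[\vt,R]$, and
satisfies $\mu((1-c_0)Q)\ge c_0\mu(Q)$.

\begin{proposition}\label{p:key}
There is $\theta_2>0$ such that, if $Q$ is balanced and $Q_i\subset Q$ are disjoint cubes
with $\sum_i|Q_i|\le\theta_2|Q|$, then
$\sum_i\mathfrak a(Q_i)\le(1-\theta_2)\mathfrak a(Q)$.
\end{proposition}

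\begin{proof}
Otherwise there are counterexamples $(u_k,\mu_k,\sigma_k)$ and $(Q_i^k)$ with $\theta_2=1/k$
and $\vt_k\to0$. Rescale so that $Q$ is the unit cube, and set $\omega_k:=\mu_k(Q)$. By
\ref{A1}, $\omega_k\le\sigma_k(Q)\le C$. Lemma~\ref{l:decay} is available in any fixed ball
inside $Q$ once $k$ is large. We pass to subsequences without further mention.

\step{1}{the limit measure}
Let $x_i:=\mu_k(Q^k_i)/\omega_k$ and $y_i:=\sigma_k(Q_i^k)/\sigma_k(Q)$. Since
$\sum_i\sqrt{x_iy_i}\to1$, we have $\sum_ix_i\to1$, $\sum_iy_i\to1$, and
$\sum_i|x_i-y_i|\to0$. The diameters of the $Q_i^k$ tend to zero. Hence the restrictions to
$Q$ of $\mu_k/\omega_k$ and $\sigma_k/\sigma_k(Q)$ converge weakly$^*$ to the same measure
$\pi$. As $Q$ is balanced, $\pi$ gives mass at least $c_0$ to the interior of $Q$.

Moreover $|\bigcup_iQ_i^k|\to0$ and $\mu_k(Q\setminus\bigcup_iQ_i^k)=o(\omega_k)$. Let $r_k$
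be the side of the original cube, so that $\mu_k'\ge r_k$. By H\"older's inequality,
\begin{equation}\label{e:small}
\int_Q(\mu_k')^{1/p}\dd x=o(\omega_k^{1/p}),\qquad r_k=o(\omega_k).
\end{equation}

\step{2}{the limit partition}
Choose $t_k=o(\omega_k^{1/p})$ such that the integral in \eqref{e:small} is $o(t_k)$. By
\ref{A2}, \ref{P1}, and \ref{P3} there are a Caccioppoli partition $(P_i)$ of $Q$ and
constants $z_i^k$ such that
\[
|P_i\cap\{|u_k-z_i^k|>t_k\}|\to0\qquad\text{for every }i .
\]
If $\sigma_k(Q)\to0$, we use \ref{P2} instead and take the trivial partition. We may assume
that $\omega_k$ and all the distances $|z_i^k-z_j^k|$ converge in $[0,+\infty]$.

Suppose that $P_i$ and $P_j$ have density $1/2$ at an interior point $x$, and that
$|z_i^k-z_j^k|\to0$. We claim that
\begin{equation}\label{e:gap}
|z_i^k-z_j^k|=o(\omega_k^{1/p}).
\end{equation}
This is clear unless $\omega_k\to0$. In that case we apply the last assertion of \ref{A3}
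with $\Sigma=\{z_i^k\}$, $\rho=\Delta=r$, and
$t=|z_i^k-z_j^k|+t_k+\omega_k^{1/(2p)}$. We obtain
\[
\limsup_k\sigma_k(B_r(x))\le\frac Cr\,|B_{2r}(x)\setminus(P_i\cup P_j)|=o(r^{n-1})
\qquad\text{as }r\to0 .
\]
Fix $r$ small. By \ref{A2} and \ref{P2}, for large $k$ the function $u_k$ is within $t_k$ of
a single constant on three quarters of $B_r(x)$. Each of $P_i$ and $P_j$ fills at least a
third of this ball. Hence $|z_i^k-z_j^k|\le4t_k$, which proves \eqref{e:gap}.

\step{3}{conclusion}
Let $x\in\operatorname{supp}\pi$ be an interior regular point of the partition. Let
$\Sigma_k$ consist of the one or two values $z_i^k$ associated with $x$; in the situation of
\eqref{e:gap} we keep only one of them. For small fixed $r$ we have
$\liminf_k\mu_k(B_r(x))/\omega_k>0$. By \eqref{e:small} and Step 2, the hypotheses of
Lemma~\ref{l:decay} then hold in $B_r(x)$ for large $k$. Therefore
\[
\pi(\overline B_{r/5}(x))\le5^{-n-1}\pi(\overline B_r(x))
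\qquad\text{for all small }r,
\]
and so $\pi(B_r(x))=o(r^n)$. By Vitali's covering lemma, the points with this property form
a $\pi$-null set. Thus, in the interior of $Q$, the measure $\pi$ is carried by the
non-regular points.

If $\sigma_k(Q)\to0$ there are no such points. Otherwise \ref{A1} gives
$\pi(B_r)\le Cr^{n-1}/\lim_k\sigma_k(Q)$, so $\pi$ vanishes on $\Hn$-null sets. In both cases
the interior of $Q$ is $\pi$-null, which contradicts Step 1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:abstract}]
We use the standard family of $3^n$ shifted dyadic grids, for which every ball lies in a cube
of one of the grids with comparable diameter. Let $K$ be a large constant, $s_j:=K^j/R$, and
\[
\mu^*(x):=\sup\{\mu(B_r(x))/|B_r|:\ \vt\le r\le R,\ r>0\}\qquad\text{for }x\in B_R .
\]
For each grid and each $j\ge1$, let $\mathcal F_j$ be the family of maximal cubes among the
balanced cubes $Q$ such that
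\begin{itemize}
\item $\mu(Q)\ge c_0s_j|Q|$;
\item $\mu(Q')\le c_0^{-1}s_j|Q'|$ for each cube $Q'\supset Q$ of the grid with diameter at
most $R$.
\end{itemize}

If $\mu^*(x)>s_j$, then $x$ lies in a cube of $\mathcal F_j$ for some grid. Indeed, let $r$
be the largest radius in $[\vt,R]$ with $\mu(B_r(x))\ge s_j|B_r|$. By \ref{A1},
$r\le CR/K$. Since $r$ is maximal, a grid cube of diameter at most $Cr$ containing
$B_{2r}(x)$ has all the required properties, for a suitable $c_0=c_0(n)$.

Now fix a grid. If $j<j'$, $Q\in\mathcal F_j$, and $Q'\in\mathcal F_{j'}$, then $Q'$ cannot
contain $Q$, provided $K>c_0^{-2}$. Order $\bigcup_j\mathcal F_j$ by inclusion. The children
of a cube $Q$ have mean density at least $c_0^2K$ times that of $Q$. For large $K$ their
total volume is therefore at most $\theta_2|Q|$. By Proposition~\ref{p:key}, the
Cauchy-Schwarz inequality, and $\mu\le\sigma$, the cubes of the $i$-th generation satisfy
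\[
\sum_Q\mu(Q)\le\sum_Q\mathfrak a(Q)\le(1-\theta_2)^{i-1}\sigma(B_{2R})
\le C(1-\theta_2)^iR^{n-1}.
\]
A point with $\mu^*(x)>s_j$ lies in at least $3^{-n}j$ of these cubes for one of the grids.
Hence there is $\gamma'>0$ such that $\mu(\{\mu^*>s/R\})\le Cs^{-\gamma'}R^{n-1}$ for all
$s>0$.

On the other hand, $\mu(Z\cap\{\mu^*\le s/R\})\le Cs|N_\vt(Z)|/R$. This follows by covering
with balls of radius $\vt$ if $\vt>0$, and by differentiation if $\vt=0$. Optimising in $s$
and decreasing the exponent if necessary, we obtain the claim.
\end{proof}

\section{Caccioppoli inequalities with two values}\label{s:cacc}

In this section we check admissibility for the two models. The same displacements are used in
both cases. Let $t,\rho,\Delta$, and $\Sigma=\{z^+,z^-\}$ be as in \ref{A3}, where possibly
$z^+=z^-$. Given $a\in(t,2t)$ and $\rho_1\in(\rho+\Delta/4,\rho+\Delta/2)$, set
\[
P^\pm:=\{|u-z^\pm|\le a\},\qquad S:=\{G>a\}.
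\]
Let $\chi$ be a cut-off function with $\chi=0$ on $B_{\rho+\Delta/2}$, $\chi=1$ outside
$B_{\rho+3\Delta/4}$, and $|\nabla\chi|\le C/\Delta$. Define
\begin{equation}\label{e:comp}
u_\pm:=\begin{cases}
z^++\chi(u-z^+)&\text{on }P^+,\\
z^-+\chi(u-z^-)&\text{on }P^-,\\
z^\pm&\text{on }S\cap B_{\rho_1},\\
u&\text{on }S\setminus B_{\rho_1}.
\end{cases}
\end{equation}
Then $\nabla u_\pm=0$ in $B_{\rho_1}$, and
$|\nabla u_\pm|\le|\nabla u|+C\Delta^{-1}\min\{G,t\}$ everywhere.

\subsection{Sharp cracks}

\begin{proposition}\label{p:sharp}
Let $u$ be a $\Lambda$-quasiminimiser, $\mu:=(1+|\nabla u|^p)\dd x$, and
$\sigma:=\mu+\Hn|_{S_u}$. Then $(u,\mu,\sigma)$ is $(C,0)$-admissible, with
$C=C(n,m,p,\Lambda)$.
\end{proposition}

\begin{proof}
Property \ref{A1} follows by testing \eqref{e:qm} with $u\one_{\Omega\setminus B_r}$, and
\ref{A2} holds with $\tilde u=u$. To prove \ref{A3}, use the coarea formula and H\"older's
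inequality to choose $a$, and then $\rho_1$, such that
\[
\Hn(B_{\rho'}\cap\partial^*S\setminus S_u)+\Hn(S\cap\partial B_{\rho_1})\le C\mathcal R .
\]
Up to null sets, $S_{u_\pm}\setminus S_u$ is contained in the union of these two sets.
Moreover, $u_\pm$ does not jump on $B_{\rho_1}\cap\partial^*S\cap\partial^*P^\pm$. Hence
\eqref{e:qm} gives
\[
\mu(B_\rho)+\Hn(B_{\rho_1}\cap\partial^*S\cap\partial^*P^\pm)\le C\mathcal R .
\]
Adding the two inequalities, we see that $S\cap B_{\rho_1}$ has perimeter at most
$C\mathcal R$. The isoperimetric inequality yields $V(2t,\rho)^{1-1/n}\le C\mathcal R$. If
$z^+=z^-$, then $u_+$ is constant in $B_{\rho_1}$ and \eqref{e:qm} also bounds
$\Hn(S_u\cap B_\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:meyers}]
Apply Theorem~\ref{t:abstract} to $Z=B_R\cap\{|\nabla u|^p>s/R\}$. Since
$\mu(Z)\ge s|Z|/R$, we get $|Z|\le CR^ns^{-1/(1-\gamma)}$. As $1/(1-\gamma)>1+\gamma$, the
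claim follows by integrating in $s$.
\end{proof}

\subsection{Diffuse cracks}
We first describe four operations on a pair $(u,v)$ of energy at most $C$, with
$\mu:=(1+v^2|\nabla u|^2)\dd x$. In the first one we assume $u\in W^{1,2}$.

\begin{enumerate}[label=(O\arabic*)]
\item\label{O1} \emph{Cutting along a level set.} Let $G$ be a $1$-Lipschitz function of $u$,
$B$ a ball, $t\ge\sqrt\e$, and $V:=|B\cap\{t<G<2t\}|$. There are $a\in(t,2t)$ and
$v_1\le v$, equal to $v$ outside $B$, such that $v_1$ vanishes where $G$ is near $a$, at
distance at least $\e$ from $\R^n\setminus B$. Moreover, for every Borel set $U$,
\[
\F^s(v_1,U)\le\F^s(v,U)+Ct^{-1}\big(\sqrt{V\mu(B)}+\sqrt\e\big).
\]
Indeed, split $(t,2t)$ into $K$ equal intervals $I$. Let $0\le\psi_I\le1$ vanish on the middle
third of $I$ and equal $1$ outside $I$, with $|\psi_I'|\le3K/t$. Set
\[
v_1:=v\max\{\psi_I(G),\,1-\dist(\cdot,\R^n\setminus B)/\e\}.
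\]
This changes $v$ only on $B\cap\{G\in I\}$. On average over $I$, the new energy of this set
is at most $C\big(\frac V{\e K}+\frac1K+\frac{\e K\mu(B)}{t^2}\big)$. Now take
$K=\lceil\frac t\e\sqrt{(V+\e)/\mu(B)}\,\rceil$.

\item\label{O2} \emph{Cutting a phase along a sphere.} If $v\one_P\in W^{1,2}$ near
$\overline B$, replace $v$ on $P$ by $\min\{v,\dist(\cdot,\partial B)/\e\}$. This costs at
most $C\e^{-1}|P\cap N_\e(\partial B)|$. Afterwards $u$ may be replaced by any constant on
$P\cap B$.

\item\label{O3} \emph{Healing.} If $u$ is constant in $B$, multiply $1-v$ by
$(1-\dist(\cdot,\R^n\setminus B)/\e)_+$. The new surface energy of $B$ is at most
$C\F^s(v,B\cap N_\e(\partial B))$.

\item\label{O4} \emph{Isolating.} Let $B$ be a ball or a cube of diameter $r\ge\e$, and let
$\bar v:=\langle\dist(\cdot,\partial B)/\e\rangle$. Replace $(u,v)$ by $(0,\bar v)$ in $B$
and by $(u,\min\{v,\bar v\})$ outside. This removes the bulk and surface energy of $B$ at a
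cost $Cr^{n-1}$.
\end{enumerate}

\begin{proposition}\label{p:diffuse}
Let $(u,v)$, $\lambda$, and $\vt$ be as in Theorem~\ref{t:diffuse}, and set
$\sigma:=\mu+\F^s(v,\cdot)$. If $\lambda$ is small, then $(u,\mu,\sigma)$ is
$(C,\vt)$-admissible in $A$, with $p=2$ and $m=1$.
\end{proposition}

\begin{proof}
By \eqref{e:eta}, $(u,v)$ minimises $\E_0$ up to $C\lambda^{1/3}$. Since
$\vt^{4n}=\lambda^{1/8}$, every error of order $\lambda^{1/4}\vt^{-4}$ is bounded by the
volume of the balls under consideration. Thus \ref{A1} follows from \ref{O4}. For \ref{A2}
take $\tilde u=u\one_{\{v>s\}}$, with $s\in(1/4,1/2)$ chosen by \eqref{e:MM} and the coarea
formula, and note that $|\{v\le1/2\}|\le C\e$. In the proof of \ref{A3} we may assume
$\mathcal R\le1$.

\step{1}{the bounds on $\mu$ and $\sigma$}
Apply \ref{O1} in $B_{\rho'}$ to obtain $a$ and $v_1$. Then $v_1\one_S$ and
$v_1\one_{P^\pm}$ belong to $W^{1,2}(B_{\rho'-\e})$. Cut $S$ along $\partial B_{\rho_1}$ by
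\ref{O2}, and call $v_2$ the resulting phase field. By averaging over $\rho_1$ we may ensure
that both the cost of this cut and $\F^s(v_2,N_\e(\partial B_{\rho_1}))$ are at most
$C(V(t,\rho')+\e)/\Delta$. With $u_\pm$ as in \eqref{e:comp}, the pairs $(u_\pm,v_2)$ are
competitors for $M_0(A)$, and
\begin{equation}\label{e:almost}
\E_0(u_\pm,v_2,A)\le M_0(A)-c\,\mu(B_\rho)+C\mathcal R .
\end{equation}
Hence $\mu(B_\rho)\le C\mathcal R$. If $z^+=z^-$, we also apply \ref{O3} in $B_{\rho_1}$ and
obtain $\F^s(v,B_\rho)\le C\mathcal R$.

\step{2}{a local gain}
Let $Q$ be a cube of side $\sqrt\e$ with $2Q\subset B_{\rho_1-\e}$ and $|S\cap Q|=|Q|/2$. We
claim that, for small $\e$, the energy of one of the two pairs $(u_\pm,v_2)$ can be lowered by
$c\,\e^{(n-1)/2}$ through a modification in $2Q$. The lower-order term plays no role, since it
changes by $O(\e^{n/2})$. If $z^+=z^-$, we set $P^-:=\emptyset$ in this step.

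Suppose that the claim fails along a sequence with $\e\to0$ and $c\to0$. Rescale $Q$ to the
unit cube, so that the damage length becomes $\sqrt\e\to0$. The rescaled energies
$\F^s(v_2,Q)$ are bounded, since otherwise \ref{O4} gives the gain. Apply \eqref{e:MM} to
$w=v_2(2\one_E-1)$ for $E=S,P^+,P^-$. Up to a subsequence these sets converge to a
Caccioppoli partition $(S_\infty,P^+_\infty,P^-_\infty)$ with $|S_\infty|=1/2$.

By \ref{P3} there is a point $x\in Q$ at which $S_\infty$ and, say, $P^+_\infty$ have density
$1/2$. For small $r$, \eqref{e:poin} gives $\F^s(v_2,B_r(x))\ge c'r^{n-1}$ eventually, with
$c'$ independent of $r$. Now $u_+=z^+$ outside $P^-$. For $r'\in(r,2r)$, cut $P^-$ along
$\partial B_{r'}(x)$, set $u_+=z^+$ in $B_{r'}(x)$, and heal this ball. On average over $r'$,
the cost of these operations is in the limit at most
$Cr^{-1}|P^-_\infty\cap B_{2r}(x)|=o(r^{n-1})$. For small fixed $r$ we thus gain
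$c'r^{n-1}/2$, a contradiction.

\step{3}{the bound on $V$}
We may assume $|S\cap B_\rho|\le|B_\rho|/4$, since otherwise
$\mathcal R\ge V(t,\rho')/\Delta\ge c\rho^{n-1}$. In a grid of side $\sqrt\e$, let $S'$ be the
union of the cubes which meet $B_\rho$ and are more than half filled by $S$. By
\eqref{e:poin}, $|(S\triangle S')\cap B_\rho|\le C\sqrt\e$. By the relative isoperimetric
inequality, at least $c|S'\cap B_\rho|^{1-1/n}\e^{(1-n)/2}$ faces of $\partial S'$ meet
$B_\rho$.

Sliding a cube across such a face, we find a cube which is exactly half filled by $S$. A fixed
fraction of these cubes have disjoint doubles and give the same sign in Step 2. By
\eqref{e:almost} the total gain cannot exceed $C\mathcal R$. Hence
$|S\cap B_\rho|^{1-1/n}\le C\mathcal R+C\e^{1/4}\le C\mathcal R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:diffuse}]
For small $\lambda$, combine Proposition~\ref{p:diffuse} with Theorem~\ref{t:abstract}.
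Otherwise $\vt\ge c$, and the claim follows from the bound on the total energy.
\end{proof}

\section{The surface term on an intermediate scale}\label{s:cell}

From now on the hypotheses of Theorem~\ref{t:rate} are in force, and
$\lambda:=\e+\delta+\eta/\e$ is small. Fix $L\in\delta\N$ with
$\lambda^{1/3}\le L\le2\lambda^{1/3}$. The \emph{fine cubes} are the sets $T=Lz+(0,L)^n$,
$z\in\Z^n$. For a half-space $H$ and $\xi\ne0$ set
\begin{gather*}
\m(H,T):=\inf\{\G(w,T): w=w_H\text{ in }N_{2\e}(\partial T)\},\\
\bar g(\xi):=\frac1{|T|}\int_\R\m(\{\xi\cdot x>s\},T)\dd s,\qquad\bar g(0):=0 .
\end{gather*}
The function $\bar g$ is positively one-homogeneous and, by periodicity, does not depend on
$T$. The next lemma reorders the periodic translates of a phase field by maxima and minima, a
device from the theory of plane-like minimisers \cite{CL,CT}.

\begin{lemma}\label{l:sort}
Let $w\in W^{1,2}_{\rm loc}$ with $|w|\le1$, and let $E:=\{w>0\}$. Let $(p_z)_{z\in\Z^n}$ be
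non-negative and finitely supported, and set $\Psi:=\sum_zp_z\one_E(\cdot+\delta z)$. Then, for
every affine function $l$,
\begin{align*}
|T|\bar g(\nabla l)\le{}&(1+C\lambda^{\frac12})\sum_zp_z\G(w,T+\delta z)\\
&+C\lambda^{-\frac12}\|\Psi-l\|_{L^1(T)}+C\lambda^{\frac16}|\nabla l||T| .
\end{align*}
Moreover,
\begin{equation}\label{e:gbar}
\gh(\xi)\le\bar g(\xi)\le\gh(\xi)+C\lambda^{1/6}|\xi| .
\end{equation}
\end{lemma}

\begin{proof}
For $0<s\le\sum_zp_z$, let $w_s(x)$ be the largest number $a$ such that the indices $z$ with
$w(x+\delta z)\ge a$ have total weight at least $s$. Set $w_s:=1$ for smaller $s$ and
$w_s:=-1$ for larger $s$. Each $w_s$ is obtained from the translates of $w$ by finitely many
maxima and minima, and $\{w_s>0\}=\{\Psi\ge s\}$. Gradients of Sobolev functions agree a.e.\
on coincidence sets. Hence, by periodicity,
\[
\int_\R\G(w_s,T)\dd s=\sum_zp_z\G(w,T+\delta z).
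\]

Let $H_s:=\{l>s\}$ and $Y:=T\cap N_{\sqrt\lambda}(\partial T)$. The shell $Y$ contains at least
$c\sqrt\lambda/\e$ disjoint layers of width $\e$. Interpolate between $w_s$ and $w_{H_s}$
across one of them, and average over the layers. Since
\[
|w_s-w_{H_s}|^2\le C\big((1-|w_s|)^2+(1-|w_{H_s}|)^2+\one_{\{\Psi\ge s\}\triangle H_s}\big),
\]
we obtain
\[
\m(H_s,T)\le(1+C\lambda^{\frac12})\G(w_s,T)
+C\lambda^{-\frac12}\big|T\cap(\{\Psi\ge s\}\triangle H_s)\big|+C\G(w_{H_s},Y).
\]
The first claim follows by integrating in $s$, because
$\int_\R\G(w_{H_s},Y)\dd s\le C|\nabla l||Y|$.

For the lower bound in \eqref{e:gbar}, let $|\nu|=1$ and $H_s:=\{x\cdot\nu>s\}$. Replace
$w_{H_s}$ by an almost minimiser for $\m(H_s,T)$ in each fine cube $T\subset Q^\nu_R$. Then
\eqref{e:ghom} gives
\[
\gh(\nu)\le\liminf_{R\to\infty}R^{1-n}\sum_{T\subset Q^\nu_R}\m(H_s,T).
\]
Integrate over $s\in(0,K)$ and use Fatou's lemma. At most $R^{n-1}(K+CL)/|T|$ cubes
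contribute, so $K\gh(\nu)\le(K+CL)\bar g(\nu)$. Now let $K\to\infty$.

For the upper bound, let $w$ be almost optimal in \eqref{e:ghom} with $s=0$. Take
$p_z=\delta^nR^{1-n}$ if $\delta z\in Q^\nu_{R+1}$, and $p_z=0$ otherwise. As $R\to\infty$,
\[
\sum_zp_z\G(w,T+\delta z)\le|T|(\gh(\nu)+o(1)).
\]
Let $\psi(x)$ be the mean of $\Psi$ over $x+(0,\delta)^n$. By \eqref{e:poin},
$\|\Psi-\psi\|_{L^1(T)}\le C\lambda|T|$. Take $T=(0,L)^n$. Since $E=H_0$ outside $Q_R^\nu$,
the difference $\psi(x)-\psi(0)$ is unchanged on $T$ if $E$ is replaced by $H_0$. It therefore
converges to $x\cdot\nu$ uniformly on $T$. We conclude by applying the first claim with
$l(x)=\psi(0)+x\cdot\nu$.
\end{proof}

\section{The rate of convergence}\label{s:rate}

Both inequalities in Theorem~\ref{t:rate} follow from one construction. It starts from either
of the following configurations, whose energy we denote by $\mathfrak E\le C$:
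\begin{itemize}
\item[(I)] $\Omega=A$, and $(u,v)$ satisfies
$\mathfrak E=\E_\eta(u,v,A)\le M_{\e,\delta,\eta}+\lambda$;
\item[(II)] $\Omega=N_b(A)$, and $u$ satisfies
$\mathfrak E=\E^\ell(u,\Omega)=M^\ell(\Omega)$.
\end{itemize}
In case (II), $u$ is a quasiminimiser with a constant independent of $\ell$. When referring to
its bulk energy we read $v=1$ and $f=\fh$. In both cases $\mu$ and $\sigma$ are as in
Section~\ref{s:cacc}, and $\varsigma$ denotes the surface part of the energy, regarded as a
measure.

\begin{proposition}\label{p:main}
There are $\beta,\kappa\in(0,1)$ such that, if $D:=\lambda^\beta$ and $\sqrt D\le b\le1$, then
in both cases
\[
\max\{M^\ell(\Omega_b),M_0(\Omega_b)\}\le\mathfrak E+Cb^{-2}D^\kappa .
\]
\end{proposition}

\begin{proof}
We call a quantity \emph{negligible} if it is bounded by $Cb^{-2}D^\kappa$ for some fixed
$\kappa>0$. Let $\gamma$ be given by Theorem~\ref{t:abstract} and set $\tau:=\gamma/40$. Choose
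$d\in L\N$ comparable to $D^{1+\tau/n}$. We take $\beta$ so small that $d\ge\vt$ and that the
finitely many errors of the form $d^{-C}\lambda^c$ below are negligible. Covering by balls of
radius comparable to $b$, we deduce from Theorem~\ref{t:abstract} that
\begin{equation}\label{e:nc}
\mu(Z)\le Cb^{-2}|N_d(Z)|^\gamma\qquad\text{for }Z\subset\Omega_{b/4}.
\end{equation}

The \emph{coarse cubes} are the cubes $Q$ of the grid $d\Z^n$ which meet $\Omega_{b/2}$. Let
$Q^*$ be the concentric ball of radius $2\sqrt n\,d$. We call $Q$ \emph{sound} if
$\sigma(2Q^*)\le\theta d^{n-1}$, where $\theta$ is a small constant. Let $\mathcal N$ be the
union of the other coarse cubes, and let $\mathcal Z$ be the family of coarse cubes meeting
$N_{6\sqrt nd}(\mathcal N)$. Then $\#\mathcal Z\le Cd^{1-n}$. Finally, $\varphi$ is an even
standard mollifier supported in $B_d$.

\step{1}{most cubes of $\mathcal Z$ carry at most two values}
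Set $t_i:=D^{1/2+(4-i)\tau}$ for $i=0,\dots,3$. Cover $\Omega_{b/2}$ by balls $B_D(x_j)$ which
meet it and whose fourfold dilations have bounded overlap. Call such a ball \emph{heavy} if
$\mu(B_{4D}(x_j))>D^{n-1+10\tau}$. The dilated heavy balls have total volume at most
$CD^{1-10\tau}\le C\sqrt D$. By \eqref{e:nc}, there are therefore at most
$Cb^{-2}D^{1-n+10\tau}$ of them.

Suppose that $B_D(x_j)$ is not heavy. Let $B_r\subset B_{4D}(x_j)$ with $r\ge d$, and let
$\tilde u$ be given by \ref{A2} on $B_r$. Then
\begin{equation}\label{e:light}
\mu(B_r)\le CD^{9\tau}r^{n-1},\qquad
t_0^{-1}\int_{B_r}|\nabla\tilde u|\dd x\le CD^{\tau/2}r^{n-1}.
\end{equation}
Call $B_r$ \emph{simple} if $V(t_0,r)\le\theta_0r^n$ for some $\Sigma$ with at most two points.
In that case, after possibly dropping one point of $\Sigma$,
\begin{equation}\label{e:two}
|B_{r/2}\cap\{\dist(u,\Sigma)>t_2\}|\le CD^{n+2\tau}\le CD^\tau d^n .
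\end{equation}
Indeed, if $\Sigma$ is $t_1$-separated we apply Lemma~\ref{l:DG} with the levels $t_0<t_1$.
Otherwise we drop one point and use the levels $11t_1<t_2$.

By \ref{P2} and \eqref{e:light}, $B_r$ is simple with a single value whenever
$\sigma(B_r)\le\theta r^{n-1}$. This applies to $2Q^*$ if $Q$ is sound and meets $B_D(x_j)$. It
also applies to $B_{4D}(x_j)$, except for at most $CD^{1-n}$ indices $j$.

For each of these remaining indices we iterate Lemma~\ref{l:cover}, starting from $B_D(x_j)$.
At each stage we apply it, after rescaling, to the partition given by \ref{A2} and \ref{P1}
with $t=t_0$. The rescaled perimeter of this partition is bounded by \ref{A1} and
\eqref{e:light}. In this way a ball of radius $r$ is covered by balls of radii
$r_i\in[cr,r/8]$ of two kinds. Those of the first kind have a simple fourfold dilation. Those
of the second kind satisfy $\sum_ir_i^{n-1-a}\le r^{n-1-a}$, where $a\in(0,1)$ is such that
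$c^{-a}\le2$. We continue with the balls of the second kind until their radius is below
$4\sqrt n\,d/c$. At most $C(D/d)^{n-1-a}$ of them are left.

Call $Q\in\mathcal Z$ \emph{bad} if it meets one of these last balls or a heavy ball. The number
of bad cubes, multiplied by $d^{n-1}$, is at most $C(d/D)^a+Cb^{-2}D^{9\tau}$, which is
negligible. For every other $Q\in\mathcal Z$, estimate \eqref{e:two} holds with $Q^*$ in place
of $B_{r/2}$, for a set $\Sigma_Q$ of at most two points. We take $\Sigma_Q$ to be a single
point if $Q$ is sound.

Next we round values down to a randomly shifted grid of mesh $t_3$. The probability that
$\Sigma_Q$ comes within $2t_2$ of the grid is at most $Ct_2/t_3=CD^\tau$. We fix a shift for
which this happens for at most $CD^\tau d^{1-n}$ cubes, and declare those bad as well. The
remaining cubes of $\mathcal Z$ are \emph{good}. Let $\bar u$ be the rounding of $u$. If $Q$ is
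good, let $a_Q^-\le a_Q^+$ be the roundings of the points of $\Sigma_Q$.

\step{2}{the surface energy}
Let $Q$ be good. If $a_Q^-=a_Q^+$, set $E_Q:=\emptyset$. Otherwise the points $z^-<z^+$ of
$\Sigma_Q$ are at least $4t_2$ apart, and we separate them at a level
$k\in(z^-+t_2,z^-+2t_2)$.

In case (I) we choose $k$ by \ref{O1} in $Q^*$, and set $w_Q:=v_1(2\one_{\{u>k\}}-1)$ and
$E_Q:=\{w_Q>0\}$. In case (II) we choose $k$ by the coarea formula and set $E_Q:=\{u>k\}$. By
\eqref{e:light}, the measure $\G(w_Q,\cdot)$, respectively the $\gh$-perimeter of $E_Q$,
exceeds $\varsigma$ on subsets of $\frac34Q^*$ by at most $CD^\tau d^{n-1}+C\sqrt\e/t_2$. The
function $u_Q:=a_Q^-+(a_Q^+-a_Q^-)\one_{E_Q}$ satisfies
\begin{equation}\label{e:agree}
|Q^*\cap\{u_Q\ne\bar u\}|\le CD^\tau d^n .
\end{equation}

Let $\psi_Q:=\varphi*\one_{E_Q}$. For a fine cube $T\subset Q$, let $l_T$ be the first-order
Taylor polynomial of $\psi_Q$ at the centre of $T$. Then $|\nabla l_T|\le C/d$, and
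$|\psi_Q-l_T|\le CL^2/d^2$ on $T$. We claim that
\begin{equation}\label{e:surf}
\sum_{Q\text{ good}}\ \sum_{T\subset Q}|T|\bar g(\nabla l_T)
\le\varsigma(\Omega)+\text{negligible}.
\end{equation}

In case (I), apply Lemma~\ref{l:sort} to $w_Q$, with $p_z$ equal to the integral of $\varphi$
over $\delta z+(0,\delta)^n$. By \eqref{e:poin}, $\|\Psi-\psi_Q\|_{L^1(Q)}\le C\lambda$. Hence
the inner sum in \eqref{e:surf} is at most
\[
\sum_zp_z\,\varsigma(Q+\delta z)+CD^\tau d^{n-1}+Cd^{-2}\lambda^{1/6}.
\]
In case (II), Jensen's inequality and \eqref{e:gbar} give the same bound, with
$\int\varphi(y)\varsigma(Q+y)\dd y$ as the first term. Summing over the disjoint cubes $Q$
proves \eqref{e:surf}.

\step{3}{the bulk energy}
For each sound $Q$, properties \ref{A2} and \ref{P4} give $W_Q\in W^{1,2}(Q^*;[-1,1])$ with
\[
\int_{Q^*}|\nabla W_Q|^2\dd x\le C\mu(Q^*),\qquad
|\{W_Q\ne u\}|\le C\sigma(Q^*)^{\frac n{n-1}}+\vt|Q^*| .
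\]
Glue these functions by a partition of unity subordinate to the cubes $2Q$, and call $W$ the
result. Set $U:=\varphi*W$. If $\theta$ is small, then for neighbouring sound cubes
$W_Q=W_{Q'}$ on half of $Q^*\cap Q'^*$. Hence, for $x\in N_{\sqrt nd}(\Omega_b)$ with
$\dist(x,\mathcal N)\ge2\sqrt n\,d$, Poincar\'e's inequality gives
\begin{equation}\label{e:U}
|\nabla U(x)|^2\le Cd^{-n}\int_{B_d(x)}|\nabla W|^2\dd y\le Cd^{-n}\mu(B_{Cd}(x)).
\end{equation}
Within the union of these balls $B_d(x)$, the set $Y:=\{W\ne u\}\cup\{v<1-\e^{1/4}\}$ has volume
at most $Cd$.

Fix such a point $x$ and let $\xi:=\nabla U(x)$. By convexity,
\begin{equation}\label{e:fhom}
\fh(\xi)=\min\Big\{\int_{(0,1)^n}f(y,\xi+\nabla\phi)\dd y:\
\phi\in W^{1,2}_{\rm per}\Big\}.
\end{equation}
Let $\phi_\xi$ be a minimiser with mean zero. Convex duality provides a periodic
divergence-free field $j$ with $j(y)\in\partial_\xi f(y,\xi+\nabla\phi_\xi(y))$. The higher
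integrability of minimisers of integrals with quadratic growth \cite{GG} gives
$\|j\|_{L^{2+c}((0,1)^n)}\le C|\xi|$. Let $\bar\jmath$ be the mean of $j$. The Legendre
transform $f^*(y,j(y))$ is non-negative and has mean $\bar\jmath\cdot\xi-\fh(\xi)$. With $j$,
$f$, and $f^*$ evaluated at $y/\delta$, we have
\[
\one_{\R^n\setminus Y}f(\cdot,\nabla W)\ge j\cdot\nabla W-f^*(\cdot,j)-\one_Y|j||\nabla W| .
\]

We integrate this inequality against $\varphi(x-\cdot)$. In the term containing
$j-\bar\jmath$ we integrate by parts, and then use Poincar\'e's inequality on $B_d(x)$ and on
each periodicity cell. For the last term we use H\"older's inequality. As
$\varphi*\nabla W(x)=\xi$, we obtain
\begin{align*}
\fh(\nabla U(x))\le{}&(1+C\e^{\frac14})\,\varphi*\big(v^2f(\cdot/\delta,\nabla u)\big)(x)\\
&+C\Big(\frac\delta d+\Big(\frac{|Y\cap B_d(x)|}{d^n}\Big)^c\Big)
\frac{\mu(B_{Cd}(x))}{d^n}.
\end{align*}
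The points $x$ with $|Y\cap B_d(x)|>d^{n+1/2}$ form a set whose $Cd$-neighbourhood has volume at
most $C\sqrt d$. By \eqref{e:nc}, the integral of the last term is therefore negligible. Thus
\begin{equation}\label{e:bulk}
\int_{\Omega_b\setminus\bigcup\mathcal Z}\fh(\nabla U)\dd x
\le\int_\Omega v^2f\Big(\frac x\delta,\nabla u\Big)\dd x+\text{negligible}.
\end{equation}
The same bound holds with $\Omega_b$ replaced by the union of the coarse cubes meeting it.

\step{4}{a competitor for $M^\ell(\Omega_b)$}
Let $s$ be uniformly distributed in $(0,1)$. In a fine cube $T$ contained in a good cube $Q$,
set $\hat u:=a_Q^+$ on $\{l_T>s\}$ and $\hat u:=a_Q^-$ elsewhere. Let $\chi$ be a smooth cut-off
function at scale $d$, equal to $1$ on $N_{4\sqrt nd}(\mathcal N)$ and to $0$ outside
$N_{5\sqrt nd}(\mathcal N)$. On the coarse cubes meeting $\Omega_b$ define
\[
u^\sharp:=0\ \text{ on the bad cubes},\qquad
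u^\sharp:=\chi\hat u+(1-\chi)U\ \text{ elsewhere}.
\]

Since $|\bigcup\mathcal Z|+|Y|\le Cd$, we have $\|u^\sharp-u\|_{L^1}\le Cd$, which controls the
lower-order term. A good cube on which $\chi\not\equiv1$ is sound, so $\hat u$ is constant on
it. There $|\hat u-U|\le Ct_3$, by \eqref{e:agree}, \eqref{e:light}, \eqref{e:U}, and the fact
that $W=u$ on most of the cube. The bulk energy of $u^\sharp$ in $\bigcup\mathcal Z$ is
therefore at most $Ct_3^2/d+C\mu(N_{Cd}(\bigcup\mathcal Z))$, which is negligible by
\eqref{e:nc}.

The set $S_{u^\sharp}$ is contained in the union of the flat pieces $T\cap\{l_T=s\}$ and of a
set $\Gamma$. The latter consists of the boundaries of the bad cubes and of the parts of the
faces of fine cubes across which $\hat u$ jumps. By the coarea formula and \eqref{e:gbar}, the
expected energy of the flat pieces is at most the left-hand side of \eqref{e:surf}.

We claim that the expectation of $\Hn(\Gamma)$ is negligible. The bad cubes were counted in
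Step 1. Define $\hat u_Q$ like $\hat u$, with $\psi_Q$ in place of $l_T$. At each point of
$\overline T$ the two definitions differ with probability at most $CL^2/d^2$. This contributes
at most $CL/d^2$ in total.

It remains to compare $\hat u_Q$ and $\hat u_{Q'}$ on the common face of two good cubes. For
every $k\in\R$, the event $\{\hat u_Q(x)>k\}$ is $\{s<\varphi*\one_{\{u_Q>k\}}(x)\}$. At most
four values are involved, so $\hat u_Q(x)\ne\hat u_{Q'}(x)$ with probability at most
$4\varphi*\one_{\{u_Q\neq u_{Q'}\}}(x)$. By \eqref{e:agree} this is at most $CD^\tau$. The faces
in question have bounded total area, so the claim follows.

Together with \eqref{e:surf} and \eqref{e:bulk}, this shows that
$\E^\ell(u^\sharp,\Omega_b)\le\mathfrak E+\text{negligible}$ for some $s$.

\step{5}{a competitor for $M_0(\Omega_b)$}
In this step $f$ is the original periodic integrand in both cases. Let $J$ be the closure of the
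union of $\Gamma$ and of the flat pieces. We start from the pair
$(u^\sharp,\langle\dist(\cdot,J)/\e\rangle)$ and make two modifications.

Suppose first that $T$ lies in a good cube with $a_Q^-<a_Q^+$ and contains a flat piece. Let
$H:=\{l_T>s\}$. Then $\chi=1$ on $T$, and the phase field equals $|w_H|$ at distance at least
$\e$ from $\partial T$. In this region we replace the phase field by $|w|$, where $w$ is almost
optimal for $\m(H,T)$, and the displacement by $a_Q^\pm$ on $\{\pm w>0\}$. The expected cost is
at most $|T|\bar g(\nabla l_T)$, up to an arbitrarily small error.

In every other fine cube $u^\sharp$ is smooth, with $|\nabla^ku^\sharp|\le Cd^{-k}$ for $k=1,2$.
Let $\xi$ be its gradient at the centre, and add to it the function
$\delta\phi_\xi(x/\delta)\langle\dist(x,\partial T)/\delta\rangle$. By \eqref{e:fhom}, the bulk
and lower-order energy of $T$ then exceed their homogenised counterparts by at most
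$Cd^{-C}(L+\delta/L)|T|$.

The remaining surface energy is at most
$C\e^{-1}|N_\e(J)\cap N_\e(\bigcup_T\partial T)|$. The set $\Gamma$ is a union of at most
$CL^{-n}$ convex $(n-1)$-dimensional polytopes of diameter at most $CL$. It therefore
contributes at most $C\Hn(\Gamma)+C\e/L^2$. A given point is within $\e$ of a flat piece with
probability at most $C\e/d$, so the flat pieces contribute at most $C\e/(Ld)$ in expectation.
All these errors are negligible, and \eqref{e:surf} and \eqref{e:bulk} give
$M_0(\Omega_b)\le\mathfrak E+\text{negligible}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rate}]
Both minimum values lie in $[0,|A|]$, so we may assume that $\lambda$ is small. We first note
that, for small $b$,
\begin{equation}\label{e:domain}
M^\ell(A_b)\le M^\ell(A)\le M^\ell(N_b(A))\le M^\ell(A_b)+Cb .
\end{equation}
Only the last inequality requires a proof. As $\partial A$ is Lipschitz, there is a smooth,
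compactly supported, inward transversal vector field $\Xi$ such that $\Phi:={\rm id}+b\,\Xi$ is
a diffeomorphism mapping $N_b(A)$ into $A_b$ for all small $b$. Let $u$ be a minimiser on
$A_b$. Since $|\nabla\Phi-I|\le Cb$, composition with $\Phi$ increases the bulk and surface
terms by at most $Cb$. Since $|u|\le1$ and $|Du|(A_b)\le C$, the same holds for the lower-order
term.

Now take $b:=D^{\kappa/3}$. Proposition~\ref{p:main} in case (I) gives
$M^\ell(A_b)\le M_{\e,\delta,\eta}+\lambda+Cb$. In case (II) we have $A\subset\Omega_b$, so it
gives $M_0(A)\le M^\ell(N_b(A))+Cb$. By \eqref{e:eta} and \eqref{e:domain}, the theorem holds
with $\alpha=\beta\kappa/3$.
\end{proof}

\appendix
\section{A covering lemma}

\begin{lemma}\label{l:cover}
For all $K,\theta>0$ there is $c>0$ with the following property. Given a Caccioppoli partition
of $B_2$ with total perimeter at most $K$, the set $\overline B_1$ can be covered by finitely
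many balls $B_{r_i}(x_i)$, with $x_i\in\overline B_1$ and $c\le r_i\le1/8$, of two kinds. For a
ball of the first kind, two pieces of the partition cover $B_{4r_i}(x_i)$ up to a set of volume
less than $\theta r_i^n$. The balls of the second kind satisfy $\sum_ir_i^{n-1}\le1/2$.
\end{lemma}

\begin{proof}
Suppose that the statement fails for $c=1/k$, for every $k\in\N$. By \ref{P3} the corresponding
partitions subconverge to a Caccioppoli partition. Each of its regular points in
$\overline B_1$ is the centre of a ball of the first kind. The other points form an $\Hn$-null
set, which can be covered by open balls centred on it with $r_i\le1/8$ and
$\sum_ir_i^{n-1}\le1/2$. Extract a finite subcover of $\overline B_1$. By convergence in
measure, it also works for the $k$-th partition when $k$ is large, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFH} L. Ambrosio, N. Fusco, J. E. Hutchinson, Higher integrability of the gradient and
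dimension of the singular set for minimisers of the Mumford-Shah functional, \emph{Calc. Var.
PDE} 16 (2003).
\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free
Discontinuity Problems}, Oxford University Press, 2000.
\bibitem{AT} L. Ambrosio, V. M. Tortorelli, On the approximation of free discontinuity problems,
\emph{Boll. Un. Mat. Ital. B} 6 (1992).
\bibitem{AS} S. N. Armstrong, C. K. Smart, Quantitative stochastic homogenization of convex
integral functionals, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).
\bibitem{BEMZ} A. Bach, T. Esposito, R. Marziani, C. I. Zeppieri, Gradient damage models for
heterogeneous materials, arXiv:2205.13966.
\bibitem{BMZ} A. Bach, R. Marziani, C. I. Zeppieri, $\Gamma$-convergence and stochastic
homogenisation of singularly-perturbed elliptic functionals, \emph{Calc. Var. PDE} 62 (2023).
\bibitem{BR} A. Bach, M. Ruf, Fluctuation estimates for the multi-cell formula in stochastic
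homogenization of partitions, arXiv:2105.13846.
\bibitem{BDV} A. Braides, A. Defranceschi, E. Vitali, Homogenization of free discontinuity
problems, \emph{Arch. Ration. Mech. Anal.} 135 (1996).
\bibitem{CL} L. A. Caffarelli, R. de la Llave, Planelike minimizers in periodic media,
\emph{Comm. Pure Appl. Math.} 54 (2001).
\bibitem{CCS} F. Cagnetti, A. Chambolle, L. Scardia, Korn and Poincar\'e-Korn inequalities for
functions with a small jump set, \emph{Math. Ann.} 383 (2022).
\bibitem{CDMSZ} F. Cagnetti, G. Dal Maso, L. Scardia, C. I. Zeppieri, $\Gamma$-convergence of
free-discontinuity problems, \emph{Ann. Inst. H. Poincar\'e C} 36 (2019).
\bibitem{CT} A. Chambolle, G. Thouroude, Homogenization of interfacial energies and construction
of plane-like minimizers in periodic media through a cell problem, \emph{Netw. Heterog. Media} 4
(2009).
\bibitem{Da} G. David, \emph{Singular Sets of Minimizers for the Mumford-Shah Functional},
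Birkh\"auser, 2005.
\bibitem{DG} E. De Giorgi, Free discontinuity problems in calculus of variations, in
\emph{Frontiers in Pure and Applied Mathematics}, North-Holland, 1991.
\bibitem{DCL} E. De Giorgi, M. Carriero, A. Leaci, Existence theorem for a minimum problem with
free discontinuity set, \emph{Arch. Ration. Mech. Anal.} 108 (1989).
\bibitem{DLF} C. De Lellis, M. Focardi, Higher integrability of the gradient for minimizers of
the 2d Mumford-Shah energy, \emph{J. Math. Pures Appl.} 100 (2013).
\bibitem{DPF} G. De Philippis, A. Figalli, Higher integrability for minimizers of the
Mumford-Shah functional, \emph{Arch. Ration. Mech. Anal.} 213 (2014).
\bibitem{GP} A. Giacomini, M. Ponsiglione, A $\Gamma$-convergence approach to stability of
unilateral minimality properties in fracture mechanics and applications, \emph{Arch. Ration.
Mech. Anal.} 180 (2006).
\bibitem{GG} M. Giaquinta, E. Giusti, On the regularity of the minima of variational integrals,
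\emph{Acta Math.} 148 (1982).
\bibitem{Ka} S. Kakutani, On equivalence of infinite product measures, \emph{Ann. of Math.} 49
(1948).
\bibitem{LL} C. Labourie, A. Lemenant, Regularity improvement for the minimizers of the
two-dimensional Griffith energy, \emph{Rend. Lincei Mat. Appl.} 34 (2023).
\bibitem{LM} C. Labourie, E. Milakis, Higher integrability of the gradient for the thermal
insulation problem, \emph{Interfaces Free Bound.} 25 (2023).
\bibitem{Le} G. P. Leonardi, Infiltrations in immiscible fluids systems, \emph{Proc. Roy. Soc.
Edinburgh Sect. A} 131 (2001).
\bibitem{Me} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order
elliptic divergence equations, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963).
\bibitem{TC} I. Tamanini, G. Congedo, Optimal segmentation of unbounded functions, \emph{Rend.
Sem. Mat. Univ. Padova} 95 (1996).
\end{thebibliography}

\end{document}
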